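\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\title[Asymptotic classification of left-invariant metrics]{Asymptotic classification of left-invariant metrics on connected Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
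We classify the asymptotically geodesic left-invariant metrics on an arbitrary connected Lie group, up to sublinear error. They correspond to the norms on a finite-dimensional vector space that are invariant under a compact group, and the correspondence preserves optimal Lipschitz constants. For Finsler metrics on completely solvable groups the error saves a power. We deduce that, under the continuum hypothesis, every homogeneous Riemannian manifold has a single asymptotic cone up to isometry. Using a recent height rigidity theorem, we also show that on a large class of unimodular solvable groups all quasiisometries have multiplicative constant one, up to a power-saving error.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Le Donne, Pallier and Xie proved that on a Heintze group or a Sol-type group any two left-invariant Riemannian distances are proportional up to a bounded error \cite{LPX}. They asked how far this extends, both to other groups and to other metrics. We solve the corresponding problem with sublinear error, for all connected Lie groups and all their geometric actions.

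An action of $G$ on a proper geodesic space $X$ is \emph{geometric} if it is continuous, isometric, proper and cocompact. It gives a function $\ell(g)=d(o,go)$ on $G$. Such functions, and the word lengths of compact generating sets, are examples of \emph{admissible lengths}: they define left-invariant pseudometrics that are asymptotically geodesic (Definition~\ref{def:admissible}). Two lengths are \emph{asymptotic} if their ratio tends to $1$ at infinity.

\begin{theorem}\label{th:classification}
Let $G$ be a noncompact connected Lie group. There are a finite-dimensional real vector space $E$, a compact group $W<\mathrm{GL}(E)$, and a map $\ell\mapsto\|\cdot\|_\ell$ from the admissible lengths on $G$ onto the $W$-invariant norms on $E$, such that
\[
\limsup_{g\to\infty}\frac{\ell_2(g)}{\ell_1(g)}=\max_{x\in E\setminus\{0\}}\frac{\|x\|_{\ell_2}}{\|x\|_{\ell_1}}
\]
for all admissible $\ell_1,\ell_2$. In particular, asymptotic classes of admissible lengths are in bijection with $W$-invariant norms.
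\end{theorem}

The pair $(E,W)$ is constructed in \S\ref{sec:connected}. For $\mathrm{SL}_n(\R)$, and also for $\R^n\rtimes\mathrm{SL}_n(\R)$, it is a Cartan subspace with the Weyl group. For the universal cover of $\mathrm{SL}_2(\R)$ it is a plane with one reflection. If $G$ is completely solvable, then $E=\g/[\g,\g]$ and $W$ is trivial.

\begin{corollary}\label{cor:unique}
All admissible lengths on $G$ are asymptotically proportional if and only if $W$ is transitive on the lines of $E$. For completely solvable $G$, this happens exactly when $H^1(G,\R)=\R$.
\end{corollary}

For a completely solvable group, let $\pi\colon G\to E=\g/[\g,\g]$ be the abelianization. A norm on $\g$ defines a left-invariant Finsler distance on $G$ and a quotient norm on $E$. The next result says that the large-scale Lipschitz constant of a map into $G$ can be read in $E$.

\begin{theorem}\label{th:maps}
Let $G$ be completely solvable, with a left-invariant Finsler distance $d$. There is $c>0$ with the following property. Let $X$ be a geodesic space, and let $\phi\colon X\to G$ satisfy
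\[
d(\phi x,\phi y)\le K d_X(x,y)+K,\qquad \|\pi\phi x-\pi\phi y\|\le\lambda d_X(x,y)+K
\]
for all $x,y$. Then, with $C$ depending only on $(G,d)$ and $K$,
\[
d(\phi x,\phi y)\le\lambda d_X(x,y)+C(1+d_X(x,y))^{1-c}.
\]
In particular, two left-invariant Finsler distances $d_1,d_2$ that induce the same norm on $E$ satisfy $|d_1-d_2|\le C(1+d_1)^{1-c}$ for some $C,c>0$.
\end{theorem}

Call a quasiisometry $\phi$ an \emph{asymptotic isometry} if $d(\phi x,\phi y)/d(x,y)\to1$ uniformly as $d(x,y)\to\infty$. Such a map induces isometries of asymptotic cones. Our cones are taken along nonprincipal ultrafilters on $\mathbb N$, with arbitrary scaling sequences tending to infinity.

\begin{theorem}\label{th:cones}
Let $X$ carry a geometric action of a connected Lie group; for instance, let $X$ be a connected homogeneous Riemannian manifold.
\begin{enumerate}
\item $X$ is asymptotically isometric to a completely solvable group with a left-invariant Finsler metric.
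\item The same finite metric spaces embed isometrically in all the asymptotic cones of $X$.
\item If the continuum hypothesis holds, all the asymptotic cones of $X$ are isometric.
\end{enumerate}
\end{theorem}

The hypothesis in (3) is necessary: when it fails, the symmetric space of $\mathrm{SL}_3(\R)$ has nonhomeomorphic cones \cite{KSTT}.

The last theorem combines Theorem~\ref{th:maps} with the bounded height theorem of the preprint \cite{OAI}, recalled in \S\ref{subsec:qi}. None of the other results depends on that preprint.

\begin{theorem}\label{th:qi}
Let $G$ be a unimodular completely solvable group whose nilradical is $[G,G]$. There are a left-invariant Riemannian distance $d$ and $c>0$ such that every quasiisometry $\phi\colon G\to G$ satisfies
\[
|d(\phi x,\phi y)-d(x,y)|\le C(1+d(x,y))^{1-c},
\]
where $C$ depends only on $(G,d)$ and the constants of $\phi$. Moreover, a finite-index subgroup of $\mathrm{QI}(G)$ consists of asymptotic isometries for every admissible length on $G$.
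\end{theorem}

The group $\mathrm{SOL}\times\R$ and the hyperbolic plane show that neither hypothesis can simply be omitted.

\subsection{Some context}

\subsubsection{Spaces of metrics}
Gromov proposed to study the set of word metrics on a group as a metric space \cite{Gromov}. For hyperbolic groups, a version of this space is studied by Oreg\'on-Reyes \cite{OR}. Theorem~\ref{th:classification} computes an asymptotic version, together with its distance, for every connected Lie group.

A description by norms was known in three situations. For groups of polynomial growth it is due to Pansu \cite{Pansu} and Breuillard \cite{Breuillard}, with a power-saving error for nilpotent groups in \cite{BLD}. For reductive groups it is due to Abels and Margulis \cite{AM}; see also \cite{BS}. Among solvable groups of exponential growth, Riemannian metrics were treated in \cite{LPX} for Heintze and Sol-type groups, and by Levitin \cite{Levitin} for higher-rank Sol-type groups under an orthogonality assumption. Ferragut has a related distance formula for horospherical products \cite{Ferragut}.

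In the last two situations the error is bounded, which is stronger than what we get. On the other hand, the solvable cases rely on a decomposition of the nilradical into commuting factors, each belonging to a negatively curved group. We make no assumption on the weights or on the brackets, and we use no curvature.

\subsubsection{Cones and quasiisometries}
In polynomial growth, the uniqueness of the cone up to isometry is again in \cite{Pansu,Breuillard}. The use of saturation and of the continuum hypothesis to compare cones comes from Kramer, Shelah, Tent and Thomas \cite{KSTT}. The topology and the bilipschitz type of the cones of general Lie groups were studied by Cornulier \cite{Co08,Co11}.

For SOL, a bounded-error form of Theorem~\ref{th:qi} is deduced in \cite{LPX} from the work of Eskin, Fisher and Whyte \cite{EFW}. Levitin has a similar result for abelian-by-abelian groups of Sol type \cite{Levitin}. We follow their scheme of first controlling heights and then recovering distances from heights. Our contribution is the second step.

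\subsubsection{The method}
Suppose that a path makes $m$ bounded jumps along an abelian normal subgroup $V$. Their total effect on the endpoint is a sum of $m$ vectors of $V$. As in Carath\'eodory's theorem, $\dim V$ of these jumps have the same effect once they are multiplied by scalars of size at most $m$. If $V$ is distorted, the new jumps cost $o(m)$. Nothing needs to be known about the action on $V$. The general case is handled one abelian layer at a time.

\subsection{Organisation of the paper}
Definitions and two elementary lemmas are in \S\ref{sec:prelim}. Theorem~\ref{th:classification} and its corollary are proved in \S\ref{sec:connected}, Theorem~\ref{th:maps} in \S\ref{sec:solvable}, and Theorems~\ref{th:cones} and~\ref{th:qi} in \S\ref{sec:applications}. In \S\ref{sec:limits} we say what the method does not give.

\section{Preliminary}\label{sec:prelim}

\subsection{Notation}
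Gothic letters denote Lie algebras, and vector subgroups are written additively. The constant $C$ may change from line to line. A \emph{completely solvable} group is a connected, simply connected solvable Lie group for which all the operators $\ad X$ have real spectrum. Equivalently, it is isomorphic to a closed connected group of real upper triangular matrices. Its exponential map is a diffeomorphism.

\subsection{Lengths}
Let $G$ be a compactly generated locally compact group. Let $|\cdot|$ be the word length of a compact symmetric generating neighborhood of $1$. On a quotient of $G$ we use the image of this neighborhood.

\begin{definition}\label{def:admissible}
A \emph{length} on $G$ is a function $\ell\colon G\to[0,\infty)$ such that $\ell(1)=0$, $\ell(g^{-1})=\ell(g)$, $\ell(gh)\le\ell(g)+\ell(h)$, and $C^{-1}|g|-C\le\ell(g)\le C|g|+C$ for some $C$. It is \emph{admissible} if for every $\eps>0$ there is $T$ such that each $g\in G$ can be written $g=g_1\cdots g_m$ with
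\begin{equation}\label{eq:chain}
|g_i|\le T,\qquad m\le\eps|g|+T,\qquad \sum_i\ell(g_i)\le\ell(g)+\eps|g|+T.
\end{equation}
\end{definition}

This is a variant of the asymptotically geodesic condition of \cite{Pansu,Breuillard}. Word lengths are admissible: group the letters of a shortest word into long blocks. So is the length of a geometric action: take widely spaced points on a geodesic and move them to the orbit.

Write $\ell_2\preceq\ell_1$ if for every $\lambda>1$ there is $C$ with $\ell_2\le\lambda\ell_1+C$. Thus two lengths are asymptotic when $\ell_1\preceq\ell_2\preceq\ell_1$. Because of the bound on $m$, a bounded error at each step of \eqref{eq:chain} is harmless. This gives two stability properties.
\begin{itemize}
\item[(S1)] A length $\ell$ is admissible if for every $\lambda>1$ there is an admissible $\ell'$ with $\ell\preceq\lambda\ell'$ and $\ell'\preceq\lambda\ell$.
\item[(S2)] Given a continuous proper homomorphism $H\to G$ with cocompact image, a length on $G$ is admissible if and only if its pullback to $H$ is.
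\end{itemize}

\subsection{Two lemmas on abelian groups}

\begin{lemma}\label{lem:linear}
Let $V\simeq\R^n$ be a closed normal subgroup of $G$. Given $v_1,\dots,v_m\in V$ and $h_1,\dots,h_m\in G$, there are real numbers $\lambda_i$ with $|\lambda_i|\le m$, at most $n$ of them nonzero, such that
\[
v_1h_1\cdots v_mh_m=(\lambda_1v_1)h_1\cdots(\lambda_mv_m)h_m.
\]
\end{lemma}

\begin{proof}
Let $w_i$ be the conjugate of $v_i$ by $h_1\cdots h_{i-1}$. Conjugation is linear on $V$, so the required identity is $\sum w_i=\sum\lambda_iw_i$. Among the $w_i$, choose a basis of their span whose determinant has the largest absolute value. By Cramer's rule every $w_i$ has coordinates in $[-1,1]$ in this basis. Take for the $\lambda_i$ the coordinates of $\sum w_i$, and $0$ at the other indices.
\end{proof}

\begin{lemma}\label{lem:stable}
Let $B$ be a locally compact abelian group and $p\colon B\to E$ a continuous proper homomorphism to a Euclidean space, with cocompact image. Let $f\colon B\to[0,\infty)$ be symmetric, subadditive and bounded on compact sets. There is a seminorm $\tau$ on $E$ such that $f(b)=\tau(p(b))+o(\|p(b)\|)$ as $b\to\infty$.
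\end{lemma}

\begin{proof}
For $x\in E$ choose $b_x$ with $p(b_x)$ at uniformly bounded distance from $x$, and put $f'(x)=f(b_x)$. Then $f-f'\circ p$ is bounded. The function $f'$ is locally bounded, and it is symmetric and subadditive up to a constant. Hence $|f'(x)-f'(y)|\le C\|x-y\|+C$. By Fekete's lemma $f'(tx)/t$ converges, as $t\to\infty$, to a seminorm $\tau(x)$. The preceding inequality makes the convergence uniform on the unit sphere.
\end{proof}

\section{Left-invariant metrics on connected Lie groups}\label{sec:connected}

We first show that certain normal subgroups can be factored out without changing the problem. We then treat the groups that have no such subgroup.

\subsection{Negligible subgroups}
In this subsection $G$ is any compactly generated locally compact group.

\begin{definition}
A closed normal subgroup $V$ of $G$ is \emph{negligible} if it is compact, or if $V\simeq\R^n$ and $|v|=o(\|v\|)$ as $v\to\infty$ in $V$.
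\end{definition}

Fix such a $V$, and write $g\mapsto\bar g$ for the projection to $\bar G=G/V$. A length $\ell$ on $G$ induces the length $\bar\ell(\bar g)=\inf_{v\in V}\ell(vg)$ on $\bar G$. If $\ell$ is admissible then so is $\bar\ell$, as one sees by projecting the decomposition \eqref{eq:chain} of an almost shortest lift.

\begin{lemma}\label{lem:lift}
Let $\ell$ be a length on $G$. For each $T$ there is $C$ such that, whenever $|g_1|,\dots,|g_m|\le T$,
\[
\ell(g_1\cdots g_m)\le\sum_i\bar\ell(\bar g_i)+m+C.
\]
\end{lemma}

The point is that the coefficient of $m$ does not depend on $T$.

\begin{proof}
Write $g_i=v_ih_i$ with $v_i\in V$ and $\ell(h_i)\le\bar\ell(\bar g_i)+1/2$. If $V$ is compact, it suffices to note that $g_1\cdots g_m\in Vh_1\cdots h_m$.

Suppose that $V\simeq\R^n$. The word lengths of the $h_i$, hence of the $v_i$, are bounded in terms of $T$. As $V$ is closed, $\|v_i\|\le T'$ for some $T'$ depending only on $T$. Lemma~\ref{lem:linear} gives
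\[
\ell(g_1\cdots g_m)\le\sum_i\ell(h_i)+n\sup\{\ell(v): v\in V,\ \|v\|\le mT'\}.
\]
The last term is $o(m)$, so it is at most $m/2+C$.
\end{proof}

\begin{proposition}\label{prop:reduction}
Let $V$ be negligible in $G$.
\begin{enumerate}
\item For admissible lengths on $G$, one has $\ell_2\preceq\ell_1$ if and only if $\bar\ell_2\preceq\bar\ell_1$.
\item Every admissible length on $\bar G$ is asymptotic to $\bar\ell$ for some admissible length $\ell$ on $G$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) An inequality $\ell_2\le\lambda\ell_1+C$ passes to the quotient. Conversely, suppose that $\bar\ell_2\le\lambda\bar\ell_1+C_0$. Given $\eps>0$, decompose $g$ as in \eqref{eq:chain} for $\ell_1$, and apply Lemma~\ref{lem:lift} to $\ell_2$:
\[
\ell_2(g)\le\lambda\sum_i\ell_1(g_i)+(C_0+1)m+C\le\lambda\ell_1(g)+(\lambda+C_0+1)\eps|g|+C'.
\]
Only the additive constant depends on $\eps$. Hence $\ell_2\preceq\lambda\ell_1$, and (1) follows.

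(2) Let $f$ be admissible on $\bar G$. For each integer $T\ge1$ put
\[
\ell_T(g)=\inf\Big\{\sum_i\big(f(\bar g_i)+1\big): g=g_1\cdots g_m,\ |g_i|\le T\Big\},
\]
the empty product being allowed. This is a length, and it is admissible for the same reason as a word length. It is nonincreasing in $T$, and $\bar\ell_T\ge f$. Lifting the decompositions \eqref{eq:chain} for $f$, we find numbers $\lambda_T>1$ tending to $1$ with $\bar\ell_T\preceq\lambda_Tf$.

By (1), $\ell_S\preceq\lambda_S\ell_T$ for all $S,T$. So we can choose $C_T\ge0$ such that
\[
\ell_S\le\lambda_S^2(\ell_T+C_T)
\]
for the finitely many $S\le T$. The same inequality holds for $S>T$ by monotonicity. Let $\ell(g)$ be the infimum of $\sum_j(\ell_{T_j}(g_j)+C_{T_j})$ over all factorizations $g=g_1\cdots g_k$ and all integers $T_j\ge1$. Then
\[
\lambda_S^{-2}\ell_S\le\ell\le\ell_S+C_S\qquad\text{for every }S.
\]
Thus $\ell$ is a length, it is admissible by (S1), and $\bar\ell$ is asymptotic to $f$.
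\end{proof}

\begin{remark}\label{rem:local}
Proposition~\ref{prop:reduction} also holds when $V$ is a finite-dimensional vector space over a nonarchimedean local field, on which $G$ acts linearly. Indeed the proof of Lemma~\ref{lem:linear} then gives $|\lambda_i|\le1$, so the new jumps stay in a compact set.

This applies to the two disconnected families in \cite[\S6.3]{LPX}: the groups $(N\times\mathbb Q_m)\rtimes\Z$, and the locally compact envelopes of the lamplighter groups. Each reduces to $\Z$ in finitely many steps. Hence all its geometric actions have asymptotically proportional lengths.
\end{remark}

\subsection{The structure of reduced groups}
Call a connected Lie group \emph{reduced} if it has no negligible subgroup of positive dimension.

\begin{lemma}\label{lem:structure}
A reduced group has the form $G=V\rtimes_\rho L$. Here $V$ is a Euclidean vector space, $L$ is connected with reductive Lie algebra, and $\rho\colon L\to\mathrm O(V)$ fixes no nonzero vector.
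\end{lemma}

\begin{proof}
We use twice the following remark. If $[X,Y]$ commutes with $X$ and $Y$, then $\exp(t^2[X,Y])$ is the commutator of $\exp tX$ and $\exp tY$. Its word length is therefore $O(t)$ as $t\to\infty$.

Let $\hat V$ be the nilradical of $G$. Its maximal compact subgroup is a torus, normal in $G$, hence trivial. So $\hat V$ is simply connected. If it were not abelian, the last nontrivial term of its lower central series would be negligible by the remark. Thus $\hat V$ is a vector group.

Apply Lemma~\ref{lem:stable} to the restriction of $|\cdot|$ to $\hat V$. The resulting seminorm $\tau$ is invariant under conjugation by $G$. Its kernel is negligible, so $\tau$ is a norm, and $G$ preserves an inner product on $\hat V$. Write $\hat V=V_0\oplus V$, where $V_0$ is the space of fixed vectors and $V$ is its orthogonal complement.

Since $[\g,\operatorname{rad}\g]\subset\hat V$, the algebra $\mathfrak q=\g/\hat V$ is reductive. The $\mathfrak q$-module $V$ is semisimple and has no invariants, so $H^2(\mathfrak q,V)=0$ by \cite[Theorem~10]{HS}. Hence $\g/V_0$ splits over $V$, and $\g=V\rtimes\mathfrak l$ for a subalgebra $\mathfrak l$ with $\mathfrak l\cap\hat V=V_0$. If $X\in\mathfrak l$ and $Y\in\operatorname{rad}\mathfrak l$, then $[X,Y]$ lies in $V_0$, which is central. The remark gives $\tau([X,Y])=0$, so $[X,Y]=0$. Thus $\mathfrak l$ is reductive.

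Let $L$ be the normalizer of $\mathfrak l$ in $G$. It is closed and $G=VL$. A vector $v\in V\cap L$ satisfies $[v,\mathfrak l]\subset V\cap\mathfrak l=0$, so $v=0$. Therefore $G=V\rtimes L$, and $L\simeq G/V$ is connected.
\end{proof}

Fix a reduced $G$. Pulling back an Iwasawa decomposition of the adjoint group of $L$, we get $L=KAN=KAK$. The group $K$ is connected, it contains the center $Z$ of $L$, and $K/Z$ is compact. As $\Ad K$ is compact, $K$ is the direct product of a compact group and a vector group $F$. Let $\varphi\colon K\to F$ be the projection. Its restriction to $Z$ is proper with cocompact image.

Let $S$ be the analytic subgroup of $L$ corresponding to the sum of the noncompact simple ideals. It contains $AN$, and it contains representatives of the Weyl group $W_0$ of $\mathfrak a$. It acts trivially on $V$, because $\mathrm O(V)$ is compact. Let $U$ be the closure of $\rho(L)$ in $\mathrm O(V)$, and put
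\[
E=\mathfrak a\oplus F\oplus V,\qquad W=W_0\times U,
\]
where $W_0$ acts on the first summand and $U$ on the last.

For $b=(H,z,v)$ in the abelian group $B=\mathfrak a\times Z\times V$, set
\[
q(b)=v\,z\exp H\in G,\qquad p(b)=(H,\varphi(z),v)\in E.
\]
Then
\begin{equation}\label{eq:law}
q(H,z,v)\,q(H',z',v')=q(H+H',zz',v+\rho(z)v').
\end{equation}
If $\Omega\subset K$ is compact and $K=\Omega Z$, then $L=KAK$ gives
\begin{equation}\label{eq:cartan}
G=\Omega\,q(B)\,\Omega.
\end{equation}

\subsection{Lengths on reduced groups}
The next lemma is a form of the boundedness of the Guichardet--Wigner cocycle \cite{GuW}. We include a proof.

\begin{lemma}\label{lem:winding}
For $H\in\mathfrak a$ and $k\in K$, let $k_t$ be the $K$-component of $\exp(tH)k$ in $KAN$. Then $\varphi(k_1)-\varphi(k)$ is bounded independently of $H$ and $k$.
\end{lemma}

\begin{proof}
Choose a basis of $\mathfrak s$ in which $\Ad K$ is orthogonal, $\Ad A$ is diagonal and $\Ad N$ is upper triangular. Then $\Ad k_t$ is obtained from $e^{t\ad H}\Ad k$ by the Gram--Schmidt process. The span of its first $j$ columns therefore has Pl\"ucker coordinates of the form $c_Ie^{t\mu_I}$.

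The real line splits into a bounded number of intervals, on each of which one fixed coordinate is largest in absolute value. On such an interval, the ratios of the other coordinates to this one are monotone with values in $[-1,1]$. So the corresponding curve in projective space has uniformly bounded length.

The orthogonal group is immersed in the product of these projective spaces over all $j$. Hence the curve $\Ad k_t|_{\mathfrak s}$ has uniformly bounded length. Finally, $\dot k_tk_t^{-1}\in\mathfrak k\cap\mathfrak s$, since $AN\subset S$ and $S$ is normal. As $\ad$ is injective on $\mathfrak s$, the curve $k_t$ has uniformly bounded length for a bi-invariant metric on $K$.
\end{proof}

\begin{lemma}\label{lem:realization}
For every $W$-invariant norm on $E$ there is a length $f$ on $G$ such that $f(q(b))-\|p(b)\|$ is bounded on $B$.
\end{lemma}

\begin{proof}
For $g=vl\in G$ and $k\in K$, write $lk=k'\exp(H')n$ in $KAN$, and put
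\[
g\cdot k=k',\qquad \sigma(g,k)=(H',\varphi(k')-\varphi(k),v)\in E.
\]
The first formula defines an action of $G$ on $K$. For $g_1=v_1l_1$ we have
\[
\sigma(g_1g,k)=\sigma(g_1,g\cdot k)+\rho(l_1)\sigma(g,k),
\]
where $\rho(l_1)$ is viewed in $W$. Also $\sigma(g,k)$ depends only on $k$ modulo $Z$. Consequently $f(g)=\sup_k\|\sigma(g,k)\|$ is finite, bounded on compact sets, subadditive and symmetric, and $f(1)=0$.

For $b=(H,z,v)$, we have $\sigma(q(b),1)=p(b)$. For general $k$, Lemma~\ref{lem:winding} gives
\[
\sigma(q(b),k)=(H',\varphi(z)+O(1),v),
\]
where $\exp H'$ is the $A$-component of $\exp(H)k$. By Kostant's convexity theorem \cite{Kostant}, $H'$ lies in the convex hull of $W_0H$. The norm being $W_0$-invariant, we get $\|p(b)\|\le f(q(b))\le\|p(b)\|+C$.

Subadditivity gives $f\le C|\cdot|$. Since $|q(b)|\le C\|p(b)\|+C$, the opposite inequality $|\cdot|\le Cf+C$ follows from \eqref{eq:cartan}.
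\end{proof}

\begin{lemma}\label{lem:norm}
For every length $\ell$ on $G$ there is a $W$-invariant norm on $E$ such that $\ell(q(b))/\|p(b)\|_\ell\to1$ as $b\to\infty$. Moreover, $\ell$ is admissible.
\end{lemma}

\begin{proof}
Put $\ell^*(H,z,v)=\sup_{u\in U}\ell(q(H,z,uv))$. By \eqref{eq:law},
\[
q(H+H',zz',u(v+v'))=q(H,z,uv)\,q(H',z',\rho(z)^{-1}uv').
\]
So $\ell^*$ is subadditive on the abelian group $B$, and similarly it is symmetric. Lemma~\ref{lem:stable} provides a seminorm $\|\cdot\|_\ell$. It is a norm, because $\ell$ is comparable to the lengths of Lemma~\ref{lem:realization}. It is $U$-invariant by construction. It is $W_0$-invariant because conjugation by a fixed element of $S$ changes $\ell$ by a bounded amount and fixes $Z$ and $V$ pointwise.

We now compare $\ell^*$ with $\ell\circ q$; this removal of rotations is in the spirit of \cite{Breuillard}. The group $L$ is the product of $S$ and its centralizer. Given $\eps>0$, we can thus find finitely many $l_j$ centralizing $S$ such that the $\rho(l_j)$ are $\eps$-dense in $U$. Since
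\[
q(H,z,uv)=(uv-\rho(l_j)v)\cdot l_j\,q(H,z,v)\,l_j^{-1},
\]
we get $\ell(q(b))\le\ell^*(b)\le\ell(q(b))+C\eps\|v\|+C_\eps$. This proves the first assertion.

For admissibility it suffices, by \eqref{eq:cartan}, to decompose $q(b)$ for $b=(H,z,v)$. Let $r=\|p(b)\|_\ell$, fix a large $D$, and put $m=\lfloor r/D\rfloor+1$. Choose $z_0=1,z_1,\dots,z_m=z$ in $Z$ with $\varphi(z_i)$ at uniformly bounded distance from $i\varphi(z)/m$. The points $q(iH/m,z_i,iv/m)$ go from $1$ to $q(b)$. Their increments are
\[
q\big(H/m,\ z_{i-1}^{-1}z_i,\ \rho(z_{i-1})^{-1}v/m\big).
\]
Each increment has $\ell$-length at most $(1+\eps)r/m+C_\eps$, with $C_\eps$ independent of $D$. The total is at most $(1+\eps)r+mC_\eps$. Taking $\eps$ small and then $D$ large gives \eqref{eq:chain}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:classification}]
Suppose first that $G$ is reduced. By Lemma~\ref{lem:norm} and \eqref{eq:cartan}, for every $\lambda>0$,
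\begin{equation}\label{eq:order}
\ell_2\preceq\lambda\ell_1\quad\Longleftrightarrow\quad\|\cdot\|_{\ell_2}\le\lambda\|\cdot\|_{\ell_1}.
\end{equation}
By Lemmas~\ref{lem:realization} and~\ref{lem:norm}, every $W$-invariant norm comes from an admissible length.

In general, factor out negligible subgroups of positive dimension until the group is reduced. Take the pair $(E,W)$ of this quotient, and let $\|\cdot\|_\ell$ be the norm of the induced length. By Proposition~\ref{prop:reduction}, both \eqref{eq:order} and surjectivity lift through each step. The formula of the theorem follows by taking the least $\lambda$ in \eqref{eq:order}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unique}]
If $W$ is transitive on lines, an invariant norm is determined by its value on one nonzero vector. Otherwise, take an invariant Euclidean norm and a unit vector $e$. The invariant norm $\max\{\|x\|/2,\ \max_{w\in W}|\langle x,we\rangle|\}$ agrees with $\|x\|$ exactly on the lines meeting $We$, so the two are not proportional. The pair $(E,W)$ of a completely solvable group is identified in \S\ref{subsec:layers}.
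\end{proof}

\section{Left-invariant Finsler metrics on completely solvable groups}\label{sec:solvable}

In this section $G$ is completely solvable, $\g$ carries a norm, $d$ is the associated Finsler distance, and $\ell(g)=d(1,g)$. Quotients carry the quotient length, also denoted by $\ell$. Every element of a quotient has a lift of the same length.

\subsection{The layers of the derived subgroup}\label{subsec:layers}
Let $R$ be the term at which the lower central series of $G$ stabilizes. This is the exponential radical of $G$. We use two classical estimates, in which $\asymp$ means equality up to multiplicative constants.
\begin{itemize}
\item[(D1)] Suppose that $G$ is nilpotent. Split $\g=\bigoplus_j\mathfrak m_j$, where $\mathfrak m_j$ complements the $(j+1)$-st term of the lower central series in the $j$-th. Then $1+\ell(\exp\sum Y_j)\asymp1+\max_j\|Y_j\|^{1/j}$ for $Y_j\in\mathfrak m_j$ \cite{Gu73}.
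\item[(D2)] In general, $1+\ell(\exp Y)\asymp\log(2+\|Y\|)$ for $Y\in\mathfrak r$ \cite{Gu80,Osin}; see also \cite[\S6]{Co08}.
\end{itemize}

Define closed connected normal subgroups
\[
[G,G]=U_0\supset U_1\supset\dots\supset U_s=\{1\}
\]
by following the lower central series of $G$ down to $R$, and then the derived series of $R$. Each $V_j=U_{j-1}/U_j$ is a normal vector subgroup of $G/U_j$. Either $G/U_j$ is nilpotent of class at least $2$ and $V_j$ is the last nontrivial term of its lower central series, or $V_j$ lies in the exponential radical of $G/U_j$. By (D1) or (D2), applied in $G/U_j$,
\begin{equation}\label{eq:holder}
\ell(\lambda v)\le Cb^{1/2}(1+\ell(v))\qquad\text{for }v\in V_j,\ b\ge1,\ |\lambda|\le b.
\end{equation}
In particular $V_j$ is negligible in $G/U_j$. So in Theorem~\ref{th:classification} we may take $E=\g/[\g,\g]$ and $W=\{1\}$. The norm attached to a Finsler length is then the quotient norm. It follows that every admissible length on $G$ is asymptotic to a Finsler length.

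\subsection{Straightening a chain}

\begin{lemma}\label{lem:sparse}
There are $C>0$ and $0<c\le1$ with the following property. Let $T\ge1$, and let $h_1,\dots,h_m\in G$ and $u_1,\dots,u_m\in[G,G]$ all have length at most $T$. Then there are $u'_1,\dots,u'_m\in[G,G]$ such that
\[
u_1h_1\cdots u_mh_m=u'_1h_1\cdots u'_mh_m,\qquad\sum_i\ell(u'_i)\le CTm^{1-c}.
\]
\end{lemma}

\begin{proof}
We prove the statement under the extra assumption $u_i\in U_j$, with an exponent $c_j$, by descending induction on $j$. For $j=s$ it is trivial, with $c_s=1$. Assume it for $j$, and let $u_i\in U_{j-1}$.

Put $b=\lceil\sqrt m\,\rceil$, and cut the indices into $M\le2m/b$ consecutive blocks of size at most $b$. In each block $I$, apply Lemma~\ref{lem:linear} to the images $\bar u_i,\bar h_i$ in $G/U_j$. Lift each $\lambda_i\bar u_i$ to an element $w_i\in U_{j-1}$ of the same length. At most $\dim G$ of these are nontrivial, so \eqref{eq:holder} gives
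\[
\sum_{i\in I}\ell(w_i)\le CTb^{1/2}.
\]
Set $H_I=\prod_{i\in I}w_ih_i$. By construction,
\[
\prod_{i\in I}u_ih_i=y_IH_I\qquad\text{with }y_I\in U_j.
\]
By the triangle inequality, $H_I$ and $y_I$ have length at most $CTb$.

Apply the induction hypothesis to the $M$ pairs $(y_I,H_I)$. It replaces the $y_I$ by elements $y'_I$ of total length at most $CTbM^{1-c_j}$, without changing the product. Define $u'_i=y'_Iw_i$ if $i$ is the first index of the block $I$, and $u'_i=w_i$ otherwise. Then
\[
\sum_i\ell(u'_i)\le CT\big(Mb^{1/2}+bM^{1-c_j}\big)\le CT\big(m^{3/4}+m^{1-c_j/2}\big).
\]
This is the claim, with $c_{j-1}=\min\{1/4,c_j/2\}$.
\end{proof}

\begin{proposition}\label{prop:straight}
Let $T\ge1$, and let $g_1,\dots,g_m\in G$ have length at most $T$. There are $X_i\in\g$ and $u_i\in G$ such that
\[
g_1\cdots g_m=u_1\exp X_1\cdots u_m\exp X_m,\qquad\|X_i\|=\|\pi g_i\|,\qquad\sum_i\ell(u_i)\le CTm^{1-c}.
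\]
In particular,
\begin{equation}\label{eq:key}
\ell(g_1\cdots g_m)\le\sum_i\|\pi g_i\|+CTm^{1-c}.
\end{equation}
\end{proposition}

\begin{proof}
Let $X_i\in\g$ be a lift of $\pi g_i$ of least norm, and put $h_i=\exp X_i$. Then $\ell(h_i)\le\|X_i\|=\|\pi g_i\|\le T$. The element $g_ih_i^{-1}$ lies in $[G,G]$ and has length at most $2T$. Apply Lemma~\ref{lem:sparse}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:maps}]
We may assume that $K\ge1$ and $r=d_X(x,y)\ge1$. Divide a geodesic from $x$ to $y$ into $m=\lceil\sqrt r\,\rceil$ equal parts, at points $x_0,\dots,x_m$. The elements $g_i=\phi(x_{i-1})^{-1}\phi(x_i)$ have length at most $T=K(r/m+1)$, and $\|\pi g_i\|\le\lambda r/m+K$. By \eqref{eq:key},
\[
d(\phi x,\phi y)\le\lambda r+Km+CK(r/m+1)m^{1-c}\le\lambda r+C'r^{1-c/2}.
\]
For the last assertion, apply this to the identity map in both directions.
\end{proof}

\section{Asymptotic cones and quasiisometries}\label{sec:applications}

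\subsection{Passing to a completely solvable group}
The groups built in this subsection are standard; compare \cite{GW,Co08,Breuillard,CKLNO}. What we need to check is that the metric can be carried along.

\begin{proof}[Proof of Theorem~\ref{th:cones}(1)]
The space $X$ is roughly isometric to the acting group $G$ with an admissible length. We first reduce to the case where $G$ is solvable and simply connected. Each step preserves the rough isometry class, and preserves admissibility by (S2).

Let $G_s$ be the quotient of $G$ by its radical, with center $Z_s$ and Iwasawa decomposition $K_sA_sN_s$. The subgroup $Z_sA_sN_s$ is closed and cocompact in $G_s$. Let $P$ be the preimage of $A_sN_s$ in $G$; it is closed, connected and solvable. A Levi subgroup of $G$ covers $G_s$, and its image under $\Ad_G$, being linear and semisimple, has finite center. Hence some central subgroup $\Lambda\simeq\Z^k$ of $G$ maps isomorphically onto a finite-index subgroup of $Z_s$. Then $P\times\Lambda$ is closed and cocompact in $G$, and we restrict $\ell$ to it.

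Extend the length to $P\times\R^k$ by giving each $(g,x)\ne1$ the value $\ell(g,[x])+C$. Here $[\,\cdot\,]\colon\R^k\to\Z^k$ is an odd map at bounded distance from the identity, and $C$ is large. Next, divide by the maximal torus of the nilradical. The resulting group is an extension of some $\R^a\times\mathbb T^b$ by a simply connected nilpotent group. The preimage of $\R^a$ is closed, cocompact, solvable and simply connected, as required.

So let $G$ be solvable and simply connected. Its negligible subgroups are connected, and the reduced quotient $\bar G=V\rtimes L$ is again solvable and simply connected. Thus $L=F$ is a vector group, and $E=F\oplus V$ is the Lie algebra of $\bar G$. Since $\|\cdot\|_\ell$ is $U$-invariant, the left-invariant Finsler metric that it defines on $\bar G$ is the flat metric of the normed space $F\oplus V$. By Theorem~\ref{th:classification}, $\ell$ is asymptotic to the Finsler length of \emph{any} norm on $\g$ whose quotient norm on $E$ is $\|\cdot\|_\ell$.

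We choose this norm so as to pass to the real shadow. The subalgebra $F$ is a Cartan subalgebra of $E$, so it is the image of a Cartan subalgebra $\mathfrak h$ of $\g$. For $Y\in\mathfrak h$, let $\iota(Y)$ act on the generalized weight space $\g^{\mathbb C}_\alpha$ as multiplication by $\sqrt{-1}\operatorname{Im}\alpha(Y)$. The $\iota(Y)$ are commuting real derivations. They preserve every ideal, take values in $[\g,\g]$, and vanish for $Y\in\mathfrak h\cap[\g,\g]$. Extend $\iota$ to $\g=\mathfrak h+[\g,\g]$ by zero on $[\g,\g]$.

The closure $\Theta$ of $\exp\iota(\g)$ is a torus of automorphisms of $G$. It acts on $E$ through $U$, because for $Y\in\mathfrak h$ the operators $\iota(Y)$ and $\ad Y$ induce the same map on $E$. Take a $\Theta$-invariant Euclidean norm $\|\cdot\|_0$ on $\g$. For small $\eps$, the norm $\max\{\|\bar Y\|_\ell,\ \eps\|Y\|_0\}$ is $\Theta$-invariant and has quotient norm $\|\cdot\|_\ell$. The group $G\rtimes\Theta$ acts isometrically on the resulting Finsler manifold $G$.

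Let $\Phi\colon G\to\Theta$ integrate $\iota$. The real shadow $G_0=\{(g,\Phi(g)^{-1}):g\in G\}$ is a subgroup of $G\rtimes\Theta$, with Lie algebra $\{Y-\iota(Y)\}$. Its weights are the real parts of those of $\g$, so it is completely solvable. It acts simply transitively on $G$. The Finsler manifold $G$ is therefore isometric to $G_0$ with a left-invariant Finsler metric.
\end{proof}

\subsection{Uniqueness of the cone}
By \emph{definable} we mean definable, with real parameters, in the ordered field of real numbers with the exponential function. This structure is o-minimal \cite{Wilkie}. In particular, a bounded definable function of $t$ has a limit as $t\to+\infty$.

Realize the completely solvable group $G$ as a closed group of upper triangular matrices. The exponential of a real triangular matrix is a definable function of it, by Hermite interpolation at the diagonal entries. So $G$, $\exp$ and $\log$ are definable. We do not claim that the distance is definable, but it is nearly so.

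\begin{lemma}\label{lem:definable}
Let $\ell$ be a Finsler length on $G$. For each $\eps>0$ there are a definable function $f$ on $G$ and a constant $C_\eps$ such that $\ell\le f\le(1+\eps)\ell+C_\eps$.
\end{lemma}

\begin{proof}
Approximating the norm from above, we may assume it polyhedral, hence definable.

We first find a definable $f_0$ with $\ell\le f_0\le C(1+\ell)$. With $\|g\|$ the operator norm, we claim that
\[
1+\ell(g)\asymp\ell(gR)+\log(2+\|g\|).
\]
The right side is at most $C(1+\ell(g))$, since the operator norm is submultiplicative. Conversely, write $g=hr$ with $r\in R$ and $\ell(h)=\ell(gR)$. The matrix $r$ is unipotent, so $\log r$ is a polynomial in $r$, and $\|r\|\le\|h^{-1}\|\|g\|$. By (D2), $\ell(r)\le C(\ell(h)+\log(2+\|g\|))$, which proves the claim. By (D1), $1+\ell(gR)$ is comparable to a definable function of $\log g$. This gives $f_0$.

For a fixed integer $m$, the function
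\[
f(g)=\inf\Big\{\sum_{i=1}^m\big(f_0(u_i)+\|X_i\|\big): g=u_1\exp X_1\cdots u_m\exp X_m\Big\}
\]
is definable, and $f\ge\ell$. Cut a geodesic from $1$ to $g$ into $m$ equal parts, and apply Proposition~\ref{prop:straight} with $T=1+\ell(g)/m$. This gives $f(g)\le(1+Cm^{-c})\ell(g)+Cm$. It remains to take $m$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cones}(2) and (3)]
By (1), we may assume that $X=G$ is completely solvable with a left-invariant Finsler distance $d$. Let $M_t$ be $G$ with the bounded metric $\min\{1,d/t\}$.

We use continuous logic \cite[\S\S5--7]{BBHU}. Consider the sentences built from the distance and the constants $0,1$, by means of the operations $x/2$ and $\max\{x-y,0\}$ and the quantifiers $\sup$ and $\inf$. They are uniformly dense among all sentences. Such a sentence $\psi$ can be evaluated on any set equipped with a $[0,1]$-valued function of two variables. Its value is $L_\psi$-Lipschitz in that function for the uniform norm, where $L_\psi$ depends only on $\psi$.

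Take $f$ from Lemma~\ref{lem:definable}, and evaluate $\psi$ on $G$ with the function $\min\{1,f(x^{-1}y)/t\}$. The value is a bounded definable function of $t$, so it converges as $t\to\infty$. It differs from $\psi(M_t)$ by at most $L_\psi(\eps+C_\eps/t)$. Since $\eps$ is arbitrary, $\psi(M_t)$ converges.

By \L o\'s's theorem, the metric ultraproducts $M=\prod_\omega M_{t_n}$, for all $\omega$ and all $t_n\to\infty$, are elementarily equivalent. Each is $\aleph_1$-saturated and has cardinality at most $2^{\aleph_0}$. Declare $(x_n)$ and $(y_n)$ equivalent when $\lim_\omega d(x_n,y_n)/t_n<\infty$. By homogeneity, each class is isometric to the corresponding asymptotic cone with its metric truncated at $1$. The classes are connected and lie at mutual distance $1$, so they are the connected components of $M$.

A finite metric space with distances $a_{ij}<1$ embeds in the cone if and only if it embeds in $M$. By saturation, this holds if and only if the sentence $\inf_x\max_{i,j}|d(x_i,x_j)-a_{ij}|$ has value $0$ in $M$. Rescaling the sequences $t_n$ removes the restriction on the diameter. This proves (2).

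Under the continuum hypothesis, a back-and-forth construction of length $\omega_1$ gives an isometry between any two of the spaces $M$. It maps components to components, so the truncated cones are isometric. A geodesic metric is the length metric of its truncation. Hence the cones themselves are isometric.
\end{proof}

\subsection{Quasiisometries of unimodular groups}\label{subsec:qi}
In a completely solvable Lie algebra, the common kernel of the diagonal characters of the adjoint representation is the nilradical $\mathfrak n$. The uniform bounded height theorem of \cite{OAI} can thus be stated as follows.

\begin{theorem}[\cite{OAI}]\label{th:height}
Let $G$ be unimodular and completely solvable, with a left-invariant Riemannian metric, and let $\pi_0\colon G\to\g/\mathfrak n$ be the projection. There is a finite group $\mathcal A<\mathrm{GL}(\g/\mathfrak n)$ such that every self-quasiisometry $\phi$ of $G$ admits $A_\phi\in\mathcal A$ with
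\[
\|\pi_0\phi(g)-\pi_0\phi(1)-A_\phi\pi_0(g)\|\le D\qquad\text{for all }g\in G.
\]
For a fixed metric on $G$ and a fixed norm on $\g/\mathfrak n$, the bound $D$ depends only on the constants of $\phi$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:qi}]
By assumption $\g/\mathfrak n=E$ and $\pi_0=\pi$. Choose an inner product on $\g$ whose quotient norm on $E$ is $\mathcal A$-invariant, and let $d$ be the associated distance. Theorem~\ref{th:height} gives
\[
\|\pi\phi x-\pi\phi y\|\le\|\pi x-\pi y\|+2D\le d(x,y)+2D.
\]
So Theorem~\ref{th:maps} applies with $\lambda=1$, and yields the upper bound on $d(\phi x,\phi y)$. Applying it to a quasi-inverse of $\phi$ yields the lower bound.

The linear map $A_\phi$ is determined by $\phi$, and $\phi\mapsto A_\phi$ defines a homomorphism $\mathrm{QI}(G)\to\mathcal A$. For $\phi$ in its kernel, the argument above works with every norm on $\g$. By \S\ref{subsec:layers}, every admissible length is asymptotic to a Finsler length. This proves the second assertion.
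\end{proof}

\section{Limitations and remaining questions}\label{sec:limits}

\subsection{The size of the error}
Corollary~\ref{cor:unique} and Remark~\ref{rem:local} answer the three questions of \cite[\S6.3]{LPX} with a sublinear error in place of a bounded one. We do not treat the bounded version here. In the generality of Theorem~\ref{th:classification} a bounded error is impossible, already for geodesic metrics on nilpotent groups \cite{Breuillard,BLD}. We made no attempt to optimize the exponent in Lemma~\ref{lem:sparse}.

\begin{question}
For a given completely solvable group, what is the best exponent in Theorem~\ref{th:maps}?
\end{question}

\subsection{Lattices}
The proof of Lemma~\ref{lem:linear} multiplies jumps by arbitrary real numbers, which cannot be done in a lattice. The conclusions do not pass to lattices either. The computation in \cite[\S6.1]{LPX} exhibits two word lengths on a lamplighter group that are not asymptotically proportional, in contrast with Remark~\ref{rem:local}.

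\subsection{Heintze groups}
Theorem~\ref{th:qi} concerns unimodular groups, so it says nothing about the conjecture of \cite{LPX} on quasiisometries of Heintze groups. For any completely solvable group, Theorem~\ref{th:maps} shows that a quasiisometry is an asymptotic isometry once it preserves the map $\pi$ up to a bounded error. It does not provide that control on $\pi$.

\end{document}
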